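# A RAY–KNIGHT TYPE THEOREM FOR LOCAL TIMES OF FRACTIONAL BROWNIAN MOTION AND RELATED GAUSSIAN PROCESSES

Claude

*Autonomous unpublished manuscript*

Let $L=\{L_T^x,x\in R\}$ be the local time, at a fixed time $T$, of fractional Brownian motion with Hurst index $H$. Let $G$ be the mean zero stationary Gaussian process with
$$EG(x)G(y)=EL_T^{x-y}.$$
If $H<1/2$, the law of $L$, on any compact interval where $L$ is positive, is absolutely continuous with respect to the law of $G^2/2$. On such intervals $L$ therefore has every almost sure property of $G^2/2$. If $H>1/2$, the two laws are mutually singular on every interval.

Absolute continuity holds more generally for Gaussian processes with stationary increments whose variance function is concave and regularly varying at zero with index in $(0,1)$. The proof uses normal approximation of wavelet coefficients in total variation, and Ramer's theorem.

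**1. Introduction.** We compare the law of the local time of a Gaussian process, as a function of the space variable, with the law of the square of a second Gaussian process. We begin with fractional Brownian motion, for which we find the critical index for this comparison.

Fix $T>0$. Let $X=\{X(t),t\in[0,T]\}$ be a continuous mean zero Gaussian process with $X(0)=0$ and $E(X(t)-X(s))^2=\sigma^2(t-s)$. Let $L=\{L^x,x\in R\}$ be its occupation density on $[0,T]$, which is continuous in all the cases we consider. The function
$$u(x)=EL^x=\int_0^T\frac{e^{-x^2/(2\sigma^2(t))}}{\sqrt{2\pi}\,\sigma(t)}\,dt \tag{1.1}$$
is a mixture of normal densities, so it is positive definite. Let $G$ be the mean zero Gaussian process with covariance $u(x-y)$.

THEOREM 1.1. *Let $\sigma^2(t)=|t|^{2H}$ and let $I$ be a compact interval of positive length.*

(i) *If $0<H<1/2$, then for every Borel set $\mathcal N\subset C(I)$,*
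$$P(G^2/2\in\mathcal N)=0\quad\Longrightarrow\quad P\Big(L\in\mathcal N,\ \min_I L>0\Big)=0. \tag{1.2}$$

(ii) *If $1/2<H<1$, the laws of $L$ and $G^2/2$ on $C(I)$ are mutually singular.*

The model for (i) is the theory of Ray [17] and Knight [10]. When $H=1/2$ and $T$ is replaced by an independent exponential time, $L$ is a diffusion in $x$ given the endpoint, and the analogue of (1.2) follows from Girsanov's theorem.

For symmetric Markov processes, the isomorphism theorems of Dynkin and Eisenbaum relate the local time to $G^2/2$, where the covariance of $G$ is the potential density. Marcus and Rosen [12, 13] use this relation to obtain exact sample path properties of local times; see [6] for a recent extension. These arguments depend on the Markov property. Theorem 1.1 shows that when $H<1/2$, the truncated potential density (1.1) still gives the right Gaussian process without it.

For fractional Brownian motion, Berman's local nondeterminism [2, 7] gives Hölder estimates for $L$ of all orders less than $\beta\wedge1$, where
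$$\beta=\frac{1-H}{2H}.$$
The closest earlier results that we know of are those of Hu, Nualart and Xu [8] and Jaramillo, Nourdin, Nualart and Peccati [9]. They concern averaged increments of $L$ at one fixed level. After normalization these have a mixed normal limit when $H\ge1/3$, and converge to a multiple of the derivative of $L$ when $H<1/3$. Theorem 1.1 concerns the law of the whole function on an interval.

Part (i) does not require self-similarity.

THEOREM 1.2. *Suppose that $\sigma^2$ is concave and nondecreasing on $[0,T]$, and regularly varying at zero with index $2H\in(0,1)$. Then (1.2) holds for every compact interval $I$.*

Thus exact moduli of continuity, laws of the iterated logarithm and variation theorems all pass from $|G|$ to $\sqrt{2L}$ on the open set $\{L>0\}$. So do properties that are not limit laws. For example, for fractional Brownian motion with $H<1/5$, Bulinskaya's lemma applied to $G'$ shows that every critical point of $L$ in $\{L>0\}$ is nondegenerate. We record the counterpart of the $L^p$ moduli of continuity of [13].

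COROLLARY 1.1. *Let $\sigma^2(t)=|t|^{2H}$, $H<1/2$, and suppose that $\beta=n+r$ with $n$ an integer and $0<r<1$. Set*
$$\sigma_0^2(h)=\frac{2^{1/(2H)}\Gamma(1+1/(2H))}{\Gamma(1+2r)\sin\pi r}\,h^{2r}.$$
*Let $p\ge1$ and let $\eta$ be standard normal. Almost surely, for all $a<b$ such that $L>0$ on $[a,b]$, the $n$th derivative of $L$ satisfies*
$$\lim_{h\downarrow0}\int_a^b\left|\frac{L^{(n)}(x+h)-L^{(n)}(x)}{\sigma_0(h)}\right|^pdx=2^{p/2}E|\eta|^p\int_a^b(L^x)^{p/2}dx. \tag{1.3}$$

Some restriction such as positivity is needed in (1.2), since $L$ has compact support. We do not prove absolute continuity in the reverse direction.

In Section 2 we condition on the slowly varying part of $X$ and estimate the Stein matrix of the Fourier coefficients of $L$. Section 3 converts such estimates into total variation bounds. In Section 4 we show that each level of wavelet coefficients of $L$ is nearly normal given the lower levels. The error at frequency $N$ is a negative power of $N$ when $\beta>1/2$, that is, when $H<1/2$. In Section 5 we compare the resulting law with that of $G^2/2$. In Section 6 we separate the two laws for $H>1/2$ by a cubic statistic.

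**2. Conditioning on the slow part of the path.** The hypotheses of Theorem 1.2 are in force until Section 6. Let
$$\kappa(\lambda)=2\hat u(\lambda)=\int_{-T}^Te^{-\lambda^2\sigma^2(t)/2}\,dt .$$
This function is even and decreases on $R_+$. By Karamata's theorem it is regularly varying at infinity with index $-1/H=-1-2\beta$. Differentiating under the integral gives
$$|\kappa^{(i)}(\lambda)|\le C_i|\lambda|^{-i}\kappa(\lambda/2)\le C_i'|\lambda|^{-i}\kappa(\lambda). \tag{2.1}$$

On the circle $\mathbb T=R/2\pi Z$, write $\hat h(k)=\int e^{-ikx}h(x)\,dx$, and let $C^\gamma$ and $W^\alpha$ be the Hölder and $L^2$ Sobolev spaces. Let $f$ be the occupation density of $X$ modulo $2\pi$. Then
$$\hat f(k)=\int_0^Te^{-ikX(t)}dt,\qquad E|\hat f(k)|^2\le T\kappa(k). \tag{2.2}$$
Hence $E\|f\|^2_{W^\alpha}<\infty$ for $\alpha<\beta$. Since $\beta>1/2$, $f$ is continuous and $E\|f\|_\infty^2<\infty$.

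We use the periodic Meyer wavelets [14, Chapter 3]. There is a smooth function $\Psi$, supported in $\{1/3\le|\lambda|\le4/3\}$, such that the functions
$$\psi_{jm}(x)=2^{-j/2}\sum_k\Psi(k/2^j)e^{ik(x-x_{jm})},\qquad x_{jm}=2\pi m2^{-j}, \tag{2.3}$$
$j\ge0$, $0\le m<2^j$, are real and form an orthonormal basis of the functions in $L^2(\mathbb T)$ with integral zero. We always write $N=2^{j+1}$. The frequencies of $\psi_{jm}$ satisfy $N/6\le|k|<N$, and $|\psi_{jm}(x)|\le CN^{1/2}(1+N|x-x_{jm}|)^{-3}$.

Let $\varepsilon>0$ be small and set
$$\theta=N^{-1/H+\varepsilon}.$$
We write $a\lesssim b$ if $a\le CN^{C'\varepsilon}b$ for all large $j$, with $C'$ independent of $\varepsilon$. In particular, $\theta\lesssim\kappa(N)\lesssim\theta$ and $N\sigma(\theta)=N^{H\varepsilon+o(1)}$.

For each $j$ we make a finite range decomposition of $X$, in the spirit of [5]. Extend $\sigma^2$ to be constant beyond $T$. By concavity, $\sigma^2(t)=\int_{(0,T]}(|t|\wedge r)\,\mathsf m(dr)$ for some measure $\mathsf m$. Set
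$$R(t)=\frac12\int_{(0,\theta]}(r-|t|)_+\,\mathsf m(dr),\qquad \sigma_Y^2(t)=\int_{(\theta,T]}(|t|\wedge r)\,\mathsf m(dr).$$
Then $\sigma^2(t)=\sigma_Y^2(t)+2R(0)-2R(t)$, so we may write
$$X(t)=Y(t)+Z(t)-Z(0). \tag{2.4}$$
Here $Y$ has stationary increments with variance function $\sigma_Y^2$ and $Y(0)=0$, and $Z$ is an independent stationary Gaussian process with covariance $R$. By concavity and regular variation, for small $\theta$,
$$\sigma^2(\theta)\ge2R(0)=\sigma^2(\theta)-\theta\,\mathsf m((\theta,T])\ge2\sigma^2(\theta/2)-\sigma^2(\theta)\ge c\,\sigma^2(\theta).$$
Thus $e^{-cN^2R(0)}$ tends to zero faster than any power of $N$.

Let $\mathcal Y=\sigma(Y,Z(0))$ and $\zeta(t)=X(t)-E(X(t)|\mathcal Y)$. The process $\zeta$ is independent of $\mathcal Y$ and has covariance $R_0(s,t)=R(t-s)-R(s)R(t)/R(0)$. Since $R$ vanishes outside $(-\theta,\theta)$,
$$R_0(s,t)=0\ \text{ if }|t-s|\ge\theta,\qquad \zeta(t)=Z(t)\ \text{ if }t\ge\theta. \tag{2.5}$$
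Let $\bar f=E(f|\mathcal Y)$. Then
$$|\hat{\bar f}(k)|\le\theta+Te^{-k^2R(0)/2}\le C\theta,\qquad |k|\ge N/6. \tag{2.6}$$

LEMMA 2.1. *For every $\gamma<\beta\wedge1$, $E\|f\|_{C^\gamma}^2<\infty$. Moreover,*
$$N^{1/2}E\|f-\bar f\|_2+E\|f-\bar f\|_\infty\lesssim N^{1/2-\beta}. \tag{2.7}$$

PROOF. Divide $[0,T]$ into consecutive intervals of length $\theta$, the last possibly shorter. Let $\xi_a$ be the integral of $\psi_{jm}(X(t))$ over the $a$th interval. Given $\mathcal Y$, the $\xi_a$ with $a$ even are independent, as are those with $a$ odd. Also,
$$\sum_a\xi_a^2\le\theta\int_0^T\psi_{jm}^2(X(t))\,dt\le\theta\|f\|_\infty,$$
and $|\langle\bar f,\psi_{jm}\rangle|\le CN^{1/2}\theta\le C\theta^{1/2}$ by (2.6). Symmetrization and Khintchine's inequality give
$$E|\langle f,\psi_{jm}\rangle|^p\le C_p\theta^{p/2}\big(1+E\|f\|_\infty^{p/2}\big).$$
Let $f_j=\sum_m\langle f,\psi_{jm}\rangle\psi_{jm}$. If $E\|f\|_\infty^{p/2}<\infty$, it follows that
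$$(E\|f_j\|_\infty^p)^{1/p}\le CN^{1/p+1/2}\theta^{1/2}=CN^{1/p-\beta+\varepsilon/2}.$$
For $p\ge4$ this is summable in $j$, so $E\|f\|_\infty^p<\infty$. By induction the bound holds for $p=4,8,16,\dots$. Since $\|f_j\|_{C^\gamma}\le CN^\gamma\|f_j\|_\infty$, taking $p$ large and $\varepsilon$ small proves the first assertion.

By (2.5) and (2.2), $E|\hat f(k)-\hat{\bar f}(k)|^2\le C(\theta\wedge\kappa(k))$. Using the first bound for $|k|\le N$ and the second for $|k|>N$, we get (2.7). □

From now on we fix $\gamma\in(1/2,\beta\wedge1)$.

Let $D$ be the Malliavin derivative and $P_s$ the Ornstein–Uhlenbeck semigroup. For a smooth functional $F$, set $UF=\int_0^\infty e^{-s}P_sDF\,ds$. We use the identity [15, Theorem 2.9.1]
$$E[(F-EF)F']=E\langle UF,DF'\rangle. \tag{2.8}$$
We apply this calculus to $\zeta$, conditionally on $\mathcal Y$, and extend the inner product bilinearly to complex vectors. Set
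$$\tau_{kl}=\langle U\hat f(k),D\hat f(-l)\rangle .$$
By Mehler's formula,
$$\tau_{kl}=kl\int_0^Te^{-i(k-l)X(t)}w_k(t)\,dt, \tag{2.9}$$
where
$$w_k(t)=\int_0^1\!\!\int_0^TR_0(s,t)\,e^{-k^2(1-a^2)R_0(s,s)/2}\,e^{-ik(X(s)-X(t)-(1-a)\zeta(s))}\,ds\,da .$$
We have $|w_k|\le\theta\sigma^2(\theta)$. For $2\theta\le t\le T-\theta$,
$$w_k(t)=\int_0^1\!\!\int_{-\theta}^{\theta}R(v)\,e^{-k^2(1-a^2)R(0)/2}\,e^{-ikA_t}\,dv\,da,$$
where $A_t=Y(t+v)-Y(t)+aZ(t+v)-Z(t)$. For these $t$, the unconditional mean of $w_k(t)$ is
$$\omega(k)=\int_0^1\!\!\int_{-\theta}^{\theta}R(v)\,e^{-k^2(\sigma^2(v)+2(1-a)R(v))/2}\,dv\,da .$$
Integrating in $a$ and using $\sigma^2(v)+2R(v)\ge2R(0)$, we find
$$0\le\kappa(k)-k^2\omega(k)\le2Te^{-k^2R(0)}. \tag{2.10}$$
The function $\omega$ decreases in $|k|$, and $\sigma^2(v)+2R(v)\le\sigma^2(\theta)$ for $|v|\le\theta$. Therefore, for $|k|\le N$,
$$\theta\sigma^2(\theta)\lesssim\omega(k)\le\theta\sigma^2(\theta),\qquad|\omega'(k)|\le\theta\sigma^3(\theta). \tag{2.11}$$

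The next lemma says that, after normalization, $\tau$ is close to the matrix of multiplication by $f$.

LEMMA 2.2.
$$\sum_{0<|k|,|l|\le N}E\left|\frac{\tau_{kl}}{kl\sqrt{\omega(k)\omega(l)}}-\hat f(k-l)\right|^2\lesssim N^{1-2\gamma}.$$

PROOF. Let $\xi=k-l$. We show that each term is
$$\lesssim\theta+N^{-2}\xi^2\kappa(\xi). \tag{2.12}$$
This suffices, because $N^2\theta\lesssim N^{1-2\gamma}$ and $\xi^2\kappa(\xi)\le C|\xi|^{1-2\gamma}$.

By (2.11), $|\sqrt{\omega(k)/\omega(l)}-1|\lesssim|\xi|/N$. By (2.2), the error made in replacing this ratio by one obeys (2.12). So does the contribution to (2.9) of the times outside $[2\theta,T-\theta]$. By (2.11) and Minkowski's inequality, it remains to prove (2.12), uniformly in $v$ and $a$, for
$$E\left|\int_{2\theta}^{T-\theta}e^{-i\xi X(t)}(e^{-ikA_t}-z)\,dt\right|^2,\qquad z=Ee^{-ikA_t}. \tag{2.13}$$

Write (2.13) as a double integral. Let $r=t-t'>0$ and $\Delta=\xi(X(t)-X(t'))$, and set
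$$b=kE\Delta A_t,\qquad b'=-kE\Delta A_{t'},\qquad c(r)=-k^2EA_tA_{t'}.$$
The integrand is
$$z^2e^{-\xi^2\sigma^2(r)/2}\left[(e^{-b}-1)(e^{-b'}-1)+e^{-b-b'}(e^{-c(r)}-1)\right]. \tag{2.14}$$
Since $\sigma_Y^2$ is nondecreasing and subadditive, the covariance of any increment of $Y$ with $Y(t+v)-Y(t)$ is at most $\sigma^2(\theta)$ in absolute value. Hence $|b|+|b'|\le C|\xi|N\sigma^2(\theta)$.

For $r\ge3\theta$, the process $Z$ does not contribute to $c(r)$, and
$$c(r)=\tfrac12k^2\big(d(r-|v|)-d(r)\big),\qquad d(r)=\sigma_Y^2(r+|v|)-\sigma_Y^2(r).$$
By concavity, $d$ is nonnegative and nonincreasing. Thus $c(r)\ge0$, and its integral telescopes, as in [13, (2.30)]:
$$\int_{3\theta}^\infty c(r)\,dr\le N^2\theta\sigma^2(\theta)\lesssim\theta .$$

Let $r_0=N^{2\varepsilon}\theta$. By regular variation, $N\sigma^2(\theta)\le\sigma(r_0)$ for large $j$. So for $r\ge r_0$,
$$|b|+|b'|\le C|\xi|\sigma(r)\le\tfrac38\xi^2\sigma^2(r)+C,$$
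and (2.14) is bounded in absolute value by
$$Ce^{-\xi^2\sigma^2(r)/8}\big(\xi^2N^2\sigma^4(\theta)+c(r)\big).$$
The integral of this over $r_0\le r\le T$ is $\lesssim N^{-2}\xi^2\kappa(\xi/2)+\theta$. The region $r<r_0$ contributes at most $Cr_0\lesssim\theta$ to (2.13). □

**3. Normal approximation in total variation.** We need a bound in which the dimension enters only logarithmically. The idea of paying a logarithm for a crude smoothness estimate comes from the HSI inequality of Ledoux, Nourdin and Peccati [11]. The localized integration by parts is of the kind used in [1].

LEMMA 3.1. *Let $F=(F_1,\dots,F_d)$ be a mean zero vector of twice Malliavin differentiable functionals, with Stein matrix $\tau_{ab}=\langle UF_a,DF_b\rangle$. Suppose that $\|DF_a\|\le M$ and $\|D^2F_a\|\le M$ almost surely for all $a$, where $M\ge d+1$. If $\eta$ is standard normal in $R^d$, then*
$$d_{TV}(F,\eta)\le C(\log M)\,E\|\tau-\mathrm{Id}\|_{HS}+C/M,$$
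*with $C$ an absolute constant.*

PROOF. Let $S=E\|\tau-\mathrm{Id}\|_{HS}$. Let $\phi$ be smooth with compact support and $|\phi|\le1$, and let $Q_s$ be the Ornstein–Uhlenbeck semigroup on $R^d$. By (2.8),
$$\frac d{ds}EQ_s\phi(F)=E\langle\mathrm{Id}-\tau,\nabla^2Q_s\phi(F)\rangle_{HS}.$$
We have
$$\nabla^2Q_s\phi(x)=\frac{E[(\eta\eta^{\mathsf T}-\mathrm{Id})\,\phi(e^{-s}x+\sqrt{1-e^{-2s}}\,\eta)]}{e^{2s}-1}.$$
By Bessel's inequality the numerator has Hilbert–Schmidt norm at most $\sqrt2$. Integrate over $[s,\infty)$, put $r^2=e^{2s}-1$ and rescale. For $r\le1/2$ this gives
$$d_{TV}(F+r\eta,\sqrt{1+r^2}\,\eta)\le CS\log(1/r), \tag{3.1}$$
where $\eta$ is independent of $F$.

We now remove $r\eta$. Let $\rho\in[0,1]$ be a smooth function of $\|\tau-\mathrm{Id}\|_{HS}$ that equals one when this norm is at most $1/4$ and zero when it is at least $1/2$. Then $E(1-\rho)\le4S$. Each entry of $A=\rho\tau^{-1}$ is a Lipschitz function of $\tau$ in the Hilbert–Schmidt norm, with an absolute constant. Since $\|UF_a\|\le M$ and $\|D\tau_{ab}\|\le2M^2$, we have $\|DA_{ab}\|\le CM^3$. By (2.8),
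$$|E\rho\,\partial_a\phi(F)|=\Big|E\,\phi(F)\sum_b\big(A_{ab}F_b-\langle UF_b,DA_{ab}\rangle\big)\Big|\le CM^5 .$$
So translation by $y$ changes the measure $E[\rho;F\in\cdot\,]$ by at most $CM^5\sum_a|y_a|$ in total variation. Therefore
$$d_{TV}(F,F+r\eta)\le CS+CM^6r.$$
Finally, $d_{TV}(\sqrt{1+r^2}\,\eta,\eta)\le C\sqrt d\,r^2$. Combine these bounds with (3.1) and take $r=M^{-7}$. □

**4. Wavelet coefficients of local times on the circle.** In this section $f$ denotes the sum of the occupation densities on $\mathbb T$ of finitely many processes
$$\{y_i+X_i(t),\ 0\le t\le T_i\}. \tag{4.1}$$
The $X_i$ are independent copies of $X$, and $y_i\in\mathbb T$ and $T_i\in(0,T]$ are fixed. We decompose each $X_i$ as in (2.4) and let $\mathcal Y$ contain all the conditioning variables. Since $f$, $\bar f$ and $\tau_{kl}$ are sums over $i$, the estimate (2.6) and Lemmas 2.1 and 2.2 remain valid.

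Let $\Lambda$ be the Fourier multiplier with symbol $-i\,\mathrm{sgn}(k)\kappa(k)^{-1/2}$. For a function $h$ on $\mathbb T$, let $s_jh$ be its Fejér mean of order $\lceil N/6\rceil$, which involves only the frequencies $|k|<N/6$. Recall that
$$\min s_jh\ge\min h,\qquad\|s_jh-h\|_\infty\le CN^{-\gamma}\|h\|_{C^\gamma}. \tag{4.2}$$
Define
$$c_{jm}(h)=\langle\Lambda h,\psi_{jm}\rangle,\qquad g_{jm}(h)=\frac{c_{jm}(h)}{\sqrt{s_jh(x_{jm})}},$$
the latter when $s_jh>0$. We write $c_j$ for the vector $(c_{jm}(f))_m$ and $c_{<j}$ for $(c_0,\dots,c_{j-1})$, and similarly for $g$.

Let $\mathcal E_j$ be the span of the wavelets of levels at most $j$, and let $\Pi_j$ be the orthogonal projection onto it. The trigonometric polynomials with frequencies $0<|k|<N/6$ lie in $\mathcal E_{j-1}$. Hence $s_jh$ is a function of $\hat h(0)$ and of the coefficients $c_{im}(h)$ with $i<j$. We refer to this as *triangularity*. Note that $\hat f(0)=\sum T_i$ is not random.

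LEMMA 4.1. *Let $\delta>0$ and $\mathcal A_j=\{\min s_jf\ge\delta\}$. Let $\eta_j$ be a standard normal vector in $R^{2^j}$, independent of $f$. There are $C,c>0$ such that, for all $j$:*

(i) *On $\mathcal A_j$, the laws of $(c_{<j},g_j)$ and $(c_{<j},\eta_j)$ differ by at most $CN^{-c}$ in total variation.*

(ii) *$P(\mathcal A_j,\ c_{<j}\in B)\le CN^{-c}$ for every Lebesgue null set $B$.*

PROOF. We may assume that $j$ is large. Let $\Lambda_j$ be the multiplier that has symbol $1/(ik\sqrt{\omega(k)})$ for $0<|k|<N/6$ and agrees with $\Lambda$ at all other frequencies. Then $\Lambda_j$ is $\Lambda$ followed by an invertible map that preserves $\mathcal E_{j-1}$ and is the identity on its orthogonal complement. Thus the coordinates of $\Pi_j\Lambda_jf$ consist of $c_j$ and an invertible linear image of $c_{<j}$.

Let $\tau^0$ be the Stein matrix, given $\mathcal Y$, of the vector $F^0=\Pi_j\Lambda_j(f-\bar f)\in\mathcal E_j$. Let $M_h$ denote multiplication by $h$. In the orthonormal Fourier basis, $M_h$ has entries $\hat h(k-l)/2\pi$. By Lemma 2.2 and (2.10),
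$$E\|\tau^0-\Pi_jM_f\Pi_j\|_{HS}\lesssim N^{1/2-\gamma}.$$
Since $\|\Pi_jM_h\Pi_j\|_{HS}\le CN^{1/2}\|h\|_2$, (2.7) allows us to replace $f$ by $\bar f$ here.

Let $\Sigma$ be the symmetric operator on $\mathcal E_j$ that equals $\Pi_{j-1}M_{\bar f}\Pi_{j-1}$ on $\mathcal E_{j-1}$ and satisfies $\Sigma\psi_{jm}=\bar f(x_{jm})\psi_{jm}$. Then
$$\|\Pi_jM_{\bar f}\Pi_j-\Sigma\|_{HS}^2\le2\sum_m\|(\bar f-\bar f(x_{jm}))\psi_{jm}\|_2^2\le CN^{1-2\gamma}\|\bar f\|_{C^\gamma}^2 .$$
By Jensen's inequality, $E\|\bar f\|_{C^\gamma}\le E\|f\|_{C^\gamma}$. Hence
$$E\|\tau^0-\Sigma\|_{HS}\lesssim N^{1/2-\gamma}.$$

The operator $\Sigma$ and the event $\Omega_j=\{\min\bar f\ge\delta/2\}$ are $\mathcal Y$-measurable, and $\Sigma\ge\delta/2$ on $\Omega_j$. On this event we apply Lemma 3.1, given $\mathcal Y$, to $\Sigma^{-1/2}F^0$. Each coordinate has the form $\langle f-\bar f,\phi\rangle$, where $\phi$ is a trigonometric polynomial whose degree and norm are bounded by a fixed power of $N$. So we can take $M$ to be a power of $N$.

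Because $\Sigma$ is block diagonal, we obtain the following. On $\Omega_j$, the conditional law of $(c_{<j},c_j)$ is within $e_j$ in total variation of a product $\nu'\otimes\nu''$, where
$$E[e_j;\Omega_j]\lesssim N^{1/2-\gamma}.$$
Here $\nu'$ is a nondegenerate normal law, and $\nu''$ is the normal law with mean $\bar c_j=(c_{jm}(\bar f))_m$ and covariance $\mathrm{diag}(\bar f(x_{jm}))$. By (2.7) and (4.2),
$$P(\mathcal A_j\setminus\Omega_j)\le(2/\delta)E\|s_jf-\bar f\|_\infty\lesssim N^{1/2-\gamma}.$$
Taking $\varepsilon$ small, we get (ii).

For (i), first replace $\nu'$ by the conditional law of $c_{<j}$ itself, at a further cost $e_j$. On $\mathcal A_j\cap\Omega_j$, Pinsker's inequality bounds the distance from $\nu''$ to the mean zero normal law with covariance $\mathrm{diag}(s_jf(x_{jm}))$ by
$$C_\delta|\bar c_j|+C_\delta\Big(\sum_m|\bar f(x_{jm})-s_jf(x_{jm})|^2\Big)^{1/2}. \tag{4.3}$$
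By (2.6), $|\bar c_j|^2\le CN\theta^2/\kappa(N)\lesssim N\theta$. For any $h$,
$$\sum_m|h(x_{jm})|^2\le CN\big(\|h\|_2^2+N^{-2\gamma}\|h\|_{C^\gamma}^2\big).$$
Apply this to $h=f-\bar f$, and use (2.7) and (4.2). We find that (4.3) has expectation $\lesssim N^{1/2-\gamma}$. This proves (i). □

Let $\nu$ be the law of an independent family of standard normal variables indexed by the pairs $(j,m)$.

THEOREM 4.1. *If $\nu(B)=0$, then $P(\min f>0,\ g(f)\in B)=0$.*

PROOF. Fix $\delta>0$ and $J$, and take the vectors $\eta_j$ independent. Let $\tilde g_j$ equal $g_j$ on $\mathcal A_j$ and $\eta_j$ otherwise. By triangularity, $\tilde g_j$ is a function of $c_{<j+1}$ and $\eta_j$. By Lemma 4.1(i), the conditional law of $\tilde g_j$ given $c_{<j}$ and $\eta_{<j}$ is within $CN^{-c}$, in mean, of the standard normal law. Summing over $j\ge J$, we get
$$d_{TV}\big((c_{<J},\tilde g_J,\tilde g_{J+1},\dots),(c_{<J},\eta_J,\eta_{J+1},\dots)\big)\le C2^{-cJ}.$$
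All the events $\mathcal A_j$ occur when $\min f\ge\delta$. Therefore
$$P(\min f\ge\delta,\ g(f)\in B)\le P\Big(\bigcap_{j\le J}\mathcal A_j,\ (g_{<J},\eta_J,\eta_{J+1},\dots)\in B\Big)+C2^{-cJ}.$$
By Fubini's theorem, the event on the right has conditional probability zero given $f$, unless $g_{<J}$ lies in a certain Lebesgue null set. The map $c_{<J}\mapsto g_{<J}$ is smooth and triangular, with nonvanishing Jacobian on its domain, so the preimage of this set is Lebesgue null. By Lemma 4.1(ii), the right-hand side is at most $C2^{-cJ}$. Let $J\to\infty$ and then $\delta\to0$. □

**5. Squares of Gaussian processes.** Choose $\alpha\in(1/2,\beta)$ with $\alpha+\gamma>\beta+1/2$. Let $\mathbb B$ be the closure of the real trigonometric polynomials in the norm $\|\cdot\|=\|\cdot\|_{C^\gamma}+\|\cdot\|_{W^\alpha}$. Let $\mathbb B_+$ be the open set of strictly positive functions in $\mathbb B$.

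For $\gamma<\gamma'<1$, the space $C^{\gamma'}\cap W^\alpha$ is contained in $\mathbb B$ and is stable under composition with smooth functions. So, by Lemma 2.1, $2\sqrt f\in\mathbb B_+$ almost surely on $\{\min f>0\}$.

Let $\mu$ be the law of the mean zero stationary Gaussian process on $\mathbb T$ with covariance
$$\frac1{2\pi}\sum_k\kappa(k)e^{ikx}=2\sum_nu(x+2\pi n). \tag{5.1}$$
By the decay of $\kappa$ and Kolmogorov's criterion, $\mu$ is a measure on $\mathbb B$. Let $\mathcal H$ be its Cameron–Martin space. Set $c_*(h)=\hat h(0)/\sqrt{2\pi\kappa(0)}$ and
$$\mathbf c(V)=\big(c_*(V),(c_{jm}(V))\big),\qquad\mathbf g(V)=\big(c_*(V^2/4),(g_{jm}(V^2/4))\big).$$
The map $\mathbf c$ is injective on $\mathbb B$, is an isometry of $\mathcal H$ onto $\ell^2$, and takes $\mu$ to $N(0,1)\otimes\nu$.

The following lemma is a form of Bony's paralinearization [4].

LEMMA 5.1. *$K=\mathbf g-\mathbf c$ is a continuously Fréchet differentiable map from $\mathbb B_+$ to $\ell^2$.*

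PROOF. The first coordinate is a polynomial in $V$. For the others, let $a_{jm}=(s_j(V^2)(x_{jm}))^{1/2}$ and
$$Q_{jm}(V,V')=c_{jm}(VV')-V(x_{jm})c_{jm}(V')-V'(x_{jm})c_{jm}(V).$$
Since $g_{jm}(V^2/4)=c_{jm}(V^2)/(2a_{jm})$,
$$K_{jm}(V)=\frac{Q_{jm}(V,V)}{2a_{jm}}+\frac{(V^2-s_j(V^2))(x_{jm})\,c_{jm}(V)}{a_{jm}(a_{jm}+V(x_{jm}))}. \tag{5.2}$$
The denominators are smooth maps from $\mathbb B_+$ to $\ell^\infty$, and they are locally bounded away from zero. So it suffices to show that the numerators come from bounded multilinear maps into $\ell^2$. For arguments of norm at most one, we bound their $\ell^2$ norms at level $j$ by $Cr_j$, where
$$r_j=\kappa(N)^{-1/2}N^{-\alpha-\gamma}.$$
By the choice of $\alpha$, $r_j$ decays geometrically.

For any $h$,
$$\sum_mc_{jm}(h)^2\le C\kappa(N)^{-1}\min\big(\|h\|_2^2,\ N^{-2\alpha}\|h\|_{W^\alpha}^2\big). \tag{5.3}$$
Together with (4.2), this handles the second numerator in (5.2).

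For the first, write $V=V_1+V_2$, where $V_1$ is obtained by a smooth Fourier cutoff that equals one for $|k|\le N/24$ and zero for $|k|\ge N/12$. Split $V'$ in the same way. Then
$$\|V_1\|_{C^\gamma}\le C,\qquad\|V_2\|_\infty\le CN^{-\gamma},\qquad\|V_2\|_2\le CN^{-\alpha}.$$
We have $Q_{jm}(V_1,V_1')=0$, because all the frequencies involved are less than $N/6$. By (5.3), each of the three terms of $Q_{jm}(V_2,V_2')$ has norm at most $Cr_j$.

For the mixed terms, note that $Q_{jm}(V_1,V_2')=c_{jm}((V_1-V_1(x_{jm}))V_2')$. By (2.1), (2.3) and summation by parts,
$$|\Lambda^*\psi_{jm}(x)|\le C\kappa(N)^{-1/2}N^{1/2}(1+N|x-x_{jm}|)^{-3}.$$
The Cauchy–Schwarz inequality now gives
$$Q_{jm}(V_1,V_2')^2\le C\kappa(N)^{-1}N^{-2\gamma}\int V_2'(x)^2(1+N|x-x_{jm}|)^{-2}dx .$$
The sum over $m$ is at most $Cr_j^2$. The other mixed term is symmetric. □

We use Ramer's theorem [16] in the following form. Let $\Theta=\mathrm{Id}+K$ be a homeomorphism between open subsets of an abstract Wiener space $(\mathbb B,\mathcal H,\mu)$. Suppose that $K$ is a continuous map into $\mathcal H$, that its derivative along $\mathcal H$ exists and is a continuous map into the Hilbert–Schmidt operators, and that $\mathrm{Id}+DK$ is everywhere invertible on $\mathcal H$. Then $\mu(\Theta(A))=0$ if and only if $\mu(A)=0$.

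LEMMA 5.2. *If $A\subset\mathbb B_+$ is a Borel set with $\mu(A)=0$, then $\mathbf g(A)$ is null for $N(0,1)\otimes\nu$.*

PROOF. Identify $\ell^2$ with $\mathcal H$ through $\mathbf c$, and let $\Theta=\mathrm{Id}+K$. Then $\mathbf g=\mathbf c\circ\Theta$. We check the hypotheses of Ramer's theorem.

A bounded operator $S:\mathbb B\to\mathcal H$ is Hilbert–Schmidt on $\mathcal H$, with
$$\|S\|_{HS}^2=\int\|SV\|_{\mathcal H}^2\,d\mu\le C\|S\|^2.$$
So Lemma 5.1 gives the required regularity.

By triangularity, $\mathbf g(V)$ determines the coordinates of $\mathbf c(V^2)$, one level at a time. Hence $\Theta$ is injective on $\mathbb B_+$. Differentiating the same recursion shows that $D\Theta(V)h=0$ implies $\mathbf c(Vh)=0$, and so $h=0$. The inclusion $\mathcal H\subset\mathbb B$ is compact. By the Fredholm alternative, $D\Theta(V)$ is invertible on $\mathbb B$ and on $\mathcal H$. By the inverse function theorem, $\Theta$ is a homeomorphism onto an open set. □

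LEMMA 5.3. *If $I\subset(-\pi,\pi)$ is compact, the law on $C(I)$ induced by $\mu$ is equivalent to the law of $\sqrt2G$.*

PROOF. By (5.1), the covariances differ by $v(x,y)=2\sum_{n\ne0}u(x-y+2\pi n)$, which is smooth on $(-\pi,\pi)^2$. Let $\chi\in C_c^\infty(-\pi,\pi)$ equal one on $I$. Expanding $\chi(x)\chi(y)v(x,y)$ in a Fourier series, we can write $v$ on $I\times I$ as a sum of the functions $\chi(x)e^{ikx}\chi(y)e^{ily}$ with rapidly decreasing coefficients.

Since $1/\kappa$ grows polynomially, so does the norm of $\chi(x)e^{ikx}$ in the reproducing kernel Hilbert space of either process on $I$. Thus $v$ belongs to the tensor square of both spaces. In particular, each covariance is dominated by a multiple of the other. The Feldman–Hájek theorem [3] gives the equivalence. □

PROOF OF THEOREM 1.2. Let $P(G^2/2\in\mathcal N)=0$. By the continuity of $X$ and $L$, it suffices to show that
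$$\Omega=\Big\{L\in\mathcal N,\ L>0\text{ on }I_{2\rho},\ \sup_{[0,T]}|X|<b\Big\}$$
has probability zero whenever $I_{2\rho}$, the open $2\rho$-neighborhood of $I$, has closure in $(-b,b)$. The hypotheses and the conclusion are invariant under multiplication of $X$ by a constant, so we take $b=\pi$.

By Lemma 5.3, the set $A=\{V\in\mathbb B_+:(V^2/4)|_I\in\mathcal N\}$ is $\mu$-null. Call $z>0$ *good* if the section of $\mathbf g(A)$ with first coordinate $z/\sqrt{2\pi\kappa(0)}$ is $\nu$-null. By Lemma 5.2, almost every $z$ is good. If $f$ is as in Section 4 and $\sum T_i$ is good, Theorem 4.1, together with the fact that $2\sqrt f\in\mathbb B_+$, shows that
$$P\Big(\min_{\mathbb T}f>0,\ f|_I\in\mathcal N\Big)=0. \tag{5.4}$$

We now use additional processes in (4.1) to fill the rest of the circle. Choose $t_0\le T/2$ with $P(\sup_{[0,2t_0]}|X|<\rho)>0$. The local time at time $t_0$ is continuous and not identically zero. So there is a nonrandom open interval $O\subset(-\rho,\rho)$ such that the event
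$$\sup_{[0,2t_0]}|X|<\rho,\quad\text{and the local time at time }t_0\text{ is positive on }O, \tag{5.5}$$
has positive probability. Cover $\mathbb T\setminus I_{2\rho}$ by translates $y_i+O$, $1\le i\le n$, each of which meets this set. Then $y_i+(-\rho,\rho)$ does not meet $I$.

Take $X_0=X$, $y_0=0$ and $T_0=T$. Choose $T_1=\dots=T_n\in[t_0,2t_0]$ so that $T+nT_1$ is good. Suppose that $\Omega$ occurs and that (5.5) holds for each of $X_1,\dots,X_n$. Then $f>0$ on $\mathbb T$ and $f=L$ on $I$. By (5.4) and independence, $P(\Omega)=0$. □

Theorem 1.1(i) is a special case of Theorem 1.2.

PROOF OF COROLLARY 1.1. Let $c_H=2^{1/(2H)}\Gamma(1+1/(2H))$. Then
$$c_H|\lambda|^{-1/H}-\hat u(\lambda)=\int_T^\infty e^{-\lambda^2t^{2H}/2}dt \tag{5.6}$$
is nonnegative and decreases rapidly at infinity. So, by adding an independent smooth Gaussian process to $G^{(n)}-G^{(n)}(0)$, we obtain a process with stationary increments and spectral density $c_H|\lambda|^{-1-2r}/2\pi$. This is a fractional Brownian motion with variance function $\sigma_0^2$; see [13, (4.31)]. By [13, Theorem 2.3], almost surely, for all $a<b$,
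$$\lim_{h\downarrow0}\int_a^b\left|\frac{G^{(n)}(x+h)-G^{(n)}(x)}{\sigma_0(h)}\right|^pdx=E|\eta|^p(b-a).$$
By Leibniz's rule, the increment of $(G^2/2)^{(n)}$ over $[x,x+h]$ is
$$(G(x)+o(1))\big(G^{(n)}(x+h)-G^{(n)}(x)\big)+O(h),$$
locally uniformly in $x$. Approximating $|G|^p$ by step functions, we obtain (1.3) with $G^2/2$ in place of $L$. Now apply (1.2) to all intervals with rational endpoints. □

**6. Singularity when $H>1/2$.** In this section $X$ is a two-sided fractional Brownian motion with $1/2<H<1$, so that $\beta<1/2$. For nonzero $\lambda_1,\lambda_2,\lambda_3$ with sum zero, set
$$\kappa_2(\lambda)=\int_Re^{-\lambda^2|t|^{2H}/2}dt=2c_H|\lambda|^{-1/H},$$
$$\kappa_3=\iint_{R^2}Ee^{-i\lambda_1X(s)-i\lambda_2X(t)}ds\,dt,\qquad\kappa_3^*=\frac12\sum_{i<l}\kappa_2(\lambda_i)\kappa_2(\lambda_l).$$
The correlation of two adjacent increments of $X$ is bounded away from $\pm1$, so $\kappa_3$ is finite and continuous. These quantities describe the third order correlations of $L$ and of $G^2/2$ at high frequencies. They agree for Brownian motion.

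LEMMA 6.1. *$\kappa_3>\kappa_3^*$ at $(\lambda_1,\lambda_2,\lambda_3)=(1-z/2,\,-1-z/2,\,z)$, for all small $z>0$.*

PROOF. Let $\Delta=X(s/2)-X(-s/2)$ and $M=X(t)-\frac12(X(s/2)+X(-s/2))$. By a change of variables, $\kappa_3=\iint Ee^{-i(\Delta+zM)}ds\,dt$. We have
$$c(s,t):=E\Delta M=\tfrac12\big(|t+s/2|^{2H}-|t-s/2|^{2H}\big),$$
$$EM^2\le\tfrac12\big(|t+s/2|^{2H}+|t-s/2|^{2H}\big)\le|t|^{2H}+|s|^{2H}.$$
Since $c$ is odd in $s$,
$$\kappa_3\ge\iint e^{-(1+z^2)|s|^{2H}/2-z^2|t|^{2H}/2}\cosh(zc(s,t))\,ds\,dt .$$
Use $\cosh x\ge1+x^2/2$. In the second term keep only the region $1\le s\le2$, $z^{-1/H}\le t\le2z^{-1/H}$, where $c(s,t)\ge c_0t^{2H-1}$. This gives
$$\kappa_3\ge\kappa_2(\sqrt{1+z^2})\,\kappa_2(z)+c_1z^{1/H-2}.$$
Since $1/H<2$, the first term on the right and $\kappa_3^*$ are both $\kappa_2(1)\kappa_2(z)+O(1)$ as $z\to0$. The last term tends to infinity. □

Fix such a point. Choose Schwartz functions $\varphi_i$, $i=1,2,3$, such that $\hat\varphi_i$ is nonnegative, positive at $\lambda_i$, and supported in a small interval around $\lambda_i$. Let $a=(2\pi)^{-2}\prod_i\hat\varphi_i(\lambda_i)$, regarded as a function on the plane $\sum\lambda_i=0$. We take the intervals so small that zero lies in none of them and in no sum of two different ones, and so that
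$$c_L:=\iint a\kappa_3\,d\lambda_1d\lambda_2>c_G:=\iint a\kappa_3^*\,d\lambda_1d\lambda_2 .$$
Let $\varphi_{i,N}(x)=N\varphi_i(Nx)$. For $\chi\ge0$ smooth with compact support, set
$$S_N(h)=N^{4\beta}\int\chi(x)\prod_{i=1}^3(\varphi_{i,N}*h)(x)\,dx .$$

LEMMA 6.2. *$S_N(L)\to c_L\int\chi(x)L^xdx$ in probability.*

PROOF. We use the classical bounds [2], [7, Sections 25 and 26]: for every even $n$ and every $\gamma'<\beta$,
$$\sup_xE(L^x)^n<\infty,\qquad E|L^x-L^y|^n\le C|x-y|^{n\gamma'}. \tag{6.1}$$
They imply that the maximum of $L$ over a compact set has all moments. Also, $F_i=\varphi_{i,N}*L$ satisfies $(E|F_i(x)|^8)^{1/8}\lesssim N^{-\beta}$.

Let $\phi$ be smooth, even, positive definite and supported in $[-1,1]$. By scaling, we can normalize it so that $|t|^{2H}=2\int_0^\infty(\phi(0)-\phi(t/r))r^{2H-1}dr$. With $\theta=N^{-1/H+\varepsilon}$, put
$$R(t)=\int_0^\theta\phi(t/r)r^{2H-1}dr.$$
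Then (2.4) and (2.5) hold, and $R(0)=c\theta^{2H}$. Note that $N^{4\beta+2}\theta^2=N^{2\varepsilon}$.

*The conditional variance.* We have $DS_N(L)=-N^{4\beta}\int_0^TJ(X(t))D\zeta(t)\,dt$, where $J(y)$ is the sum of
$$\int\chi(x)\varphi_{1,N}'(x-y)F_2(x)F_3(x)\,dx$$
and the two analogous terms. By Hölder's and Minkowski's inequalities, $E\int|J(y)|^2L^ydy\lesssim N^{2-4\beta}$. The Gaussian Poincaré inequality gives
$$E\,\mathrm{Var}(S_N(L)|\mathcal Y)\le2\theta R(0)N^{8\beta}E\int|J(y)|^2L^ydy\lesssim N^{2\beta-1}.$$
For small $\varepsilon$ this tends to zero. It remains to find the limit of $E(S_N(L)|\mathcal Y)$.

*Reduction to nearby times.* Write $F_i(x)=\int_0^T\varphi_{i,N}(x-X(t_i))\,dt_i$. Removing the times $t_i<\theta$ changes $F_i$ by $O(\theta)$ in $L^1(dx)$. It therefore changes $S_N(L)$ by $O(N^{4\beta}\theta)=o(1)$ in $L^1(P)$.

For $t\ge\theta$, $E(\varphi_{i,N}(x-X(t))|\mathcal Y)$ is uniformly smaller than any power of $N$, because $\hat\varphi_i$ vanishes near zero. If $|t_1-t_3|$ or $|t_2-t_3|$ exceeds $2\theta$, one of the three times is at distance more than $\theta$ from the other two. By (2.5), such triples make a negligible contribution to the conditional mean.

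In the remaining triples we restrict $t_3$ to $\mathcal T=[3\theta,T-2\theta]$ and replace $\chi(x)$ by $\chi(X(t_3))$. The error is $O(N^{2\varepsilon}(\theta+N^{-1}))$. Thus, up to a term that tends to zero in $L^1(P)$, $E(S_N(L)|\mathcal Y)$ is the conditional mean of
$$\int_{\mathcal T}\chi(X(t))\,w(t)\,dt, \tag{6.2}$$
where, by Fourier inversion,
$$w(t)=N^{4\beta}\iint a(\lambda/N)\iint_{|v_1|,|v_2|\le2\theta}\exp\Big(-i\sum_{l=1}^2\lambda_l\big(X(t+v_l)-X(t)\big)\Big)dv\,d\lambda .$$

*Averaging.* We have $|w|\lesssim1$. By scaling and monotone convergence, $Ew(t)\to c_L$. For jointly normal mean zero $A$ and $A'$, $|\mathrm{Cov}(e^{iA},e^{iA'})|\le|EAA'|$. Hence
$$|\mathrm{Cov}(w(t),w(t'))|\lesssim N^2\theta^2|t-t'|^{2H-2},\qquad|t-t'|\ge8\theta .$$
So the integral of $w-Ew$ over any subinterval of $\mathcal T$ has $L^2(P)$ norm $\lesssim(\theta+N^2\theta^2)^{1/2}\lesssim N^{-2\beta}$.

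Divide $\mathcal T$ into $\lceil N^\beta\rceil$ equal intervals, and on each replace $\chi(X(t))$ by its value at the left endpoint. We obtain
$$E\Big|\int_{\mathcal T}\chi(X(t))(w(t)-Ew(t))\,dt\Big|\lesssim N^{-\beta}+N^{-\beta H}.$$
Therefore (6.2) converges in $L^1(P)$ to $c_L\int_0^T\chi(X(t))\,dt=c_L\int\chi(x)L^xdx$. Since $R(0)\to0$, conditioning this limit on $\mathcal Y$ changes it by $o(1)$ in $L^1(P)$. □

LEMMA 6.3. *$S_N(G^2/2)\to c_G\int\chi\,G^2/2\,dx$ in probability.*

PROOF. Since $\int\varphi_i=0$, we have $\varphi_{i,N}*(G^2/2)=GA_i+B_i$, where
$$A_i=\varphi_{i,N}*G,\qquad B_i(x)=\frac12\int\varphi_{i,N}(x-y)(G(y)-G(x))^2dy .$$
By (5.6), $E(G(x)-G(y))^2\le C|x-y|^{2\beta}$. So $A_i=O(N^{-\beta})$ and $B_i=O(N^{-2\beta})$ in every $L^p(P)$, and
$$\prod_i(GA_i+B_i)=G^3A_1A_2A_3+G^2(A_1A_2B_3+A_1B_2A_3+B_1A_2A_3)+O(N^{-5\beta}).$$

We compute the second moment of $\int\chi G^3A_1A_2A_3$ by Wick's formula. By the choice of supports, $EA_i(x)A_l(x)=0$ for $i\ne l$. By (5.6), the covariance of $A_i(x)$ with $G(y)$ or with $A_l(y)$ is at most $CN^{-2\beta}(1+N|x-y|)^{-2}$ in absolute value. A pairing in which some factor $A$ is joined to a factor at the other point contributes $O(N^{-6\beta-1})$. In any other nonzero pairing, all six factors $A$ are joined to factors $G$, and the contribution is $O(N^{-12\beta})$. Both are $o(N^{-8\beta})$, so this term is negligible.

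The process $\Xi_N=N^{4\beta}A_1A_2B_3$ is stationary and bounded in $L^2(P)$. For $x\ne y$, the covariance of $N^\beta(G(x+z/N)-G(x))$ and $N^\beta(G(y+z'/N)-G(y))$ is bounded by $C|zz'|^\beta$. It tends to zero, because $u$ is smooth away from the origin. By Wick's formula and dominated convergence, $\mathrm{Cov}(\Xi_N(x),\Xi_N(y))\to0$. Approximating $\chi G^2$ by step functions, we get $\int\chi G^2(\Xi_N-E\Xi_N)\to0$ in $L^1(P)$.

Finally, let $u_i=\varphi_{i,N}*u$. Using the supports again,
$$E\Xi_N=N^{4\beta}\int\varphi_{3,N}\,(u_1-u_1(0))(u_2-u_2(0))\,dx=N^{4\beta}\int\varphi_{3,N}\,u_1u_2\,dx.$$
By (5.6), this tends to $\frac14\iint a\,\kappa_2(\lambda_1)\kappa_2(\lambda_2)\,d\lambda_1d\lambda_2$. Adding the two analogous terms completes the proof. □

PROOF OF THEOREM 1.1(ii). Take $\chi$ supported in the interior of $I$. Both $L$ and $G^2$ grow at most polynomially, so multiplying either by $1_I$ changes $S_N$ by $o(1)$. We may therefore regard $S_N$ as a function on $C(I)$. Pass to a subsequence along which the limits in Lemmas 6.2 and 6.3 hold almost surely, and set
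$$\mathcal N_\chi=\Big\{h\in C(I):S_N(h)\to c_L\int\chi h,\ \int\chi h\ne0\Big\}.$$
Since $c_L\ne c_G$, $P(G^2/2\in\mathcal N_\chi)=0$.

Take countably many functions $\chi$ whose positivity sets cover the interior of $I$. Let $\mathcal N$ consist of the zero function and all the corresponding sets $\mathcal N_\chi$. Then $P(G^2/2\in\mathcal N)=0$ and $P(L\in\mathcal N)=1$. □
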